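# Near-Optimal Quantum Lower Bounds for Detecting Trees and Other Sparse Subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *subgraph detection problem* for a fixed graph $H$ asks whether an $n$-vertex graph, given by its adjacency matrix, contains a copy of $H$. Every tree can be detected with $O(n^{3/2})$ quantum queries, and paths with $O(n)$. The recent superlinear lower bounds for subgraph detection concern patterns with cycles, leaving the complexity of trees open.

We show that the exponent $3/2$ is optimal. For every $\epsilon>0$, almost all large trees require $\Omega(n^{3/2-\epsilon})$ quantum queries to detect. We also construct a pattern of treewidth two that requires $\Omega(n^{2-\epsilon})$ queries, where the best previous bound was $\Omega(n^{13/12})$. Together, these results determine the largest exponent of subgraph detection at every treewidth. All our lower bounds hold for approximate degree.

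## 1. Introduction

For a graph $H$, let $\mathrm{SUB}_{H,n}\colon\{0,1\}^{\binom n2}\to\{0,1\}$ be the function that tells whether its input graph has a subgraph isomorphic to $H$. Throughout, $H$ is fixed and $n$ grows. We write $Q(f)$ for the bounded-error quantum query complexity of $f$. We write $\widetilde{\deg}(f)$ for its *approximate degree*, the least degree of a real polynomial within $1/3$ of $f$ at every point. Beals et al. [2] proved that $Q(f)\ge\widetilde{\deg}(f)/2$.

Unstructured search gives $Q(\mathrm{SUB}_{H,n})=\Omega(n)$ whenever $H$ has an edge, and for a long time nothing better was known for any pattern. Gilani and Zhou [10] recently obtained the first superlinear bounds, for cliques and complete bipartite graphs. Further results followed quickly and are summarized in Table 1.

| Pattern | Quantum queries | Reference |
|---|---|---|
| Paths, subdivided claws | $O(n)$ | Belovs and Reichardt [3] |
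| Any forest | $O(n^{3/2})$ | Childs and Kothari [8] |
| Connected and nonbipartite | $\Omega(n^{13/12})$ | Cornelissen, Gilani, and Zhou [9] |
| Four-cycle | $\Omega(n^{19/18})$ | Lee [11] |
| 2-connected, $v$ vertices | $\Omega(n^{1+\frac{1}{6(v-1)}})$ | Senge [18] |
| Almost all trees | $\Omega(n^{3/2-\epsilon})$ | This paper |
| A graph of treewidth 2 | $\Omega(n^{2-\epsilon})$ | This paper |

*Table 1. Bounds for subgraph detection. Here $\epsilon>0$ is an arbitrary constant.*

### 1.1. Trees

A graph that avoids a fixed forest has $O(n)$ edges, and these can be listed with $O(n^{3/2})$ quantum queries. Childs and Kothari [8] improved this to $\tilde O(n^{3/2-1/(\mathrm{vc}(H)+1)})$, where $\mathrm{vc}$ is the vertex cover number. Belovs and Reichardt [3] gave $O(n)$-query algorithms for paths and subdivided claws. To our knowledge, it has remained possible that $O(n)$ queries suffice for every tree. We prove that no exponent below $3/2$ does.

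A rooted tree $T$ is a *limb* of $H$ if $T\subseteq H$ and every edge of $H$ that meets a nonroot vertex of $T$ is an edge of $T$. In particular, $T$ is a limb of itself.

**Theorem 1.1.** *For every $\epsilon>0$, there is a rooted tree $T$ of maximum degree $3$ such that every graph $H$ having $T$ as a limb satisfies*
$$\widetilde{\deg}(\mathrm{SUB}_{H,n})=\Omega(n^{3/2-\epsilon}).$$

By the algorithm of [8], the $\epsilon$ cannot be removed for any single tree. Schwenk [17] proved that for any rooted tree $T$, the fraction of $k$-vertex trees having $T$ as a limb tends to $1$ as $k\to\infty$. The behavior in Theorem 1.1 is therefore typical.

**Corollary 1.2.** *Fix $\epsilon>0$. For all but a vanishing fraction of the trees $H$ on $k$ vertices, as $k\to\infty$,*
$$\Omega(n^{3/2-\epsilon})\le Q(\mathrm{SUB}_{H,n})\le O(n^{3/2}).$$

### 1.2. Treewidth two and beyond

One step above forests, there are already patterns for which quantum algorithms must read essentially the whole input.

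**Theorem 1.3.** *For every $\epsilon>0$, there is a graph $H$ of treewidth $2$ with*
$$\widetilde{\deg}(\mathrm{SUB}_{H,n})=\Omega(n^{2-\epsilon}).$$

The largest previous exponent known to us at treewidth two is $13/12$ [9]. By Theorems 1.1 and 1.3, the supremum of the query exponent over patterns of treewidth at most $w$ equals $3/2$ for $w=1$ and equals $2$ for every $w\ge2$.

Our constructions also apply to arbitrary patterns of large width. The *core* of $H$ is a smallest subgraph to which $H$ has a homomorphism.

**Theorem 1.4.** *For every $\epsilon>0$, there is $w$ such that for all graphs $H$:*

(i) *if the core of $H$ has pathwidth at least $w$, then $\widetilde{\deg}(\mathrm{SUB}_{H,n})=\Omega(n^{3/2-\epsilon})$;*

(ii) *if the core of $H$ has treewidth at least $w$, then $\widetilde{\deg}(\mathrm{SUB}_{H,n})=\Omega(n^{2-\epsilon})$.*

Our patterns grow rapidly as $\epsilon\to0$. We do not improve the bounds for particular small graphs such as the triangle, and we do not classify the trees of linear complexity.

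### 1.3. Previous approaches

The lower bounds in [9, 11] compare a random graph that avoids a cycle with one in which the cycle is planted. We proceed instead by *hardness amplification*. This method was introduced for approximate degree by Bun and Thaler [7], and developed by Sherstov and Wu [20] into near-optimal bounds on the threshold degree and sign-rank of $\mathrm{AC}^0$.

One round of amplification has three parts. A hard function is composed with a gadget. The dual object for the composition is then moved onto inputs of low weight, in a way that low-degree polynomials cannot detect. Finally, those inputs are re-encoded with few variables. Constantly many rounds yield near-linear degree.

Two other works are close to ours. Sherstov [19] carried out amplification within DNF formulas of constant width and polynomial size. Bun, Kothari, and Thaler [6] obtained hard circuits of linear size by composing a large circuit with smaller hard circuits.

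### 1.4. Our approach

An embedding of a tree resembles a certificate for a circuit. At an OR gate one chooses a neighbor, and at an AND gate the tree branches. The pattern is fixed, so the circuit needs constant depth and bounded AND fan-in. The host has $n$ vertices, so the circuit needs size $O(n)$.

In Section 4, we run the amplification scheme of [7, 20] under these constraints and obtain approximate degree $n^{1-\epsilon}$. This intermediate result can also be derived by combining [19] with the argument of [6], and we claim only a short direct proof of it.

We then gain a further factor of $\sqrt n$ by letting each variable be the OR of a row of the adjacency matrix. Two obstacles arise.

First, a host with a few dense rows may contain the tree for irrelevant reasons. The hard distribution must therefore be supported *exactly* on matrices with at most one nonzero entry per row. The usual dual objects for OR have tails that violate this condition. In Section 5, we replace them with a complex-valued random matrix that has tiny entries and the same multilinear moments as the desired distribution.

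Second, a tree can fold back on itself, so an embedding need not follow the circuit. In Section 6, we mark the extremities of the tree with edges that have no counterpart in the rest of the host. Every embedding must permute these edges, which is enough to recover a certificate.

## 2. Preliminaries

### 2.1. General

We let $[m]=\{1,\dots,m\}$ and $\mathbb N=\{0,1,2,\dots\}$. The *weight* of $v\in\mathbb N^R$ is $|v|=\sum v_i$. For a finitely supported function $\phi$ and a polynomial $p$, we put $\langle\phi,p\rangle=\sum_x\phi(x)p(x)$. Following [20], we write $\operatorname{orth}\phi\ge d$ if $\langle\phi,p\rangle=0$ for all $p$ of degree less than $d$. The symbol $f\circ g$ denotes $f$ applied to copies of $g$ on disjoint variables.

### 2.2. Approximate degree

Let $\deg_\epsilon(f)$ be the least degree of a polynomial within $\epsilon$ of $f$ pointwise. Standard error reduction gives
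$$\deg_{1/2-\eta}(f)=\Omega(\eta^2\,\widetilde{\deg}(f)),\qquad 0<\eta<1/2. \tag{2.1}$$
In particular, $\deg_{2/5}(f)=\Omega(\widetilde{\deg}(f))$.

By linear programming duality, $\deg_\epsilon(f)\ge d$ implies the existence of $\psi$ with $\|\psi\|_1=1$, $\operatorname{orth}\psi\ge d$, and $\langle\psi,f\rangle>\epsilon$.

**Proposition 2.1** (cf. [20, Propositions 2.1 and 2.2]). *Let $\mu_0,\mu_1$ be finitely supported distributions with $\operatorname{orth}(\mu_0-\mu_1)\ge d\ge1$. For every $\ell\ge 1$ and every polynomial $P$, the mapping*
$$z\mapsto\Big\langle\bigotimes_{j=1}^N\mu_{z_j}^{\otimes\ell},\,P\Big\rangle$$
*is a polynomial on $\{0,1\}^N$ of degree at most $(\deg P)/d$.*

*Proof.* The expectation of a monomial factors over the $N$ blocks. The $j$th factor depends on $z_j$ only if the monomial has degree at least $d$ in that block. ∎

We also use the following symmetrization, which goes back to Ambainis [1].

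**Fact 2.2** ([20, Corollary 2.13]). *Let $P$ be a polynomial in $y_1,\dots,y_\theta\in\{0,e_1,\dots,e_R\}\subset\mathbb R^R$. The average of $P$ over all $y$ with $y_1+\dots+y_\theta=v$ is a polynomial of degree at most $\deg P$ on $\{v\in\mathbb N^R:|v|\le\theta\}$.*

### 2.3. Programs

A *program of height $t$* has gates arranged in levels $0,1,\dots,t$. The gates of level $0$ are the variables. A gate of level $i\ge1$ is the OR of one or more *terms*, each belonging to that gate alone. Each term is the AND of two gates of level $i-1$, possibly equal. The gates of level $t$ are the outputs, and there is one output unless we say otherwise. The *size* is the number of variables plus the number of terms. We identify a program with the function it computes.

Consider a collection of nonconstant monotone DNF formulas of width at most $w$, with $s$ terms in all, over $N$ variables. By splitting each conjunction into a binary tree, we can compute them with a multi-output program of height $\lceil\log_2w\rceil+1$ and size $N+O(ws)$.

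### 2.4. Partite graphs

For a graph $K$, a *$K$-partite graph* has disjoint vertex classes $U_v$ for $v\in V(K)$. It has edges between $U_v$ and $U_{v'}$ only if $vv'\in E(K)$. A *transversal* is a choice of $u_v\in U_v$ for each $v$ such that $u_vu_{v'}$ is an edge whenever $vv'\in E(K)$.

## 3. Auxiliary results

### 3.1. Basic dual objects

Our tool for moving mass is the corrector of Razborov and Sherstov [14], in the form given by Sherstov and Wu.

**Lemma 3.1** ([20, Lemma 3.2]). *Let $u\in\mathbb N^R$, and let $D<|u|$ be a natural number. There is $\zeta_u\colon\mathbb N^R\to\mathbb R$ supported on $\{u\}\cup\{v:|v|\le D\}$ such that*
$$\zeta_u(u)=1,\qquad \|\zeta_u\|_1\le1+2^D\binom{|u|}{D},\qquad \operatorname{orth}\zeta_u>D.$$

We also need a dual object for OR with polynomially small error. The construction follows Špalek [21] and [20, Lemma B.2], with the dependence on the error made explicit.

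**Lemma 3.2.** *Let $\Delta\ge2$ and $d\ge1$ be integers, and put $L=4\Delta d$. There are finitely supported distributions $\mu_0,\mu_1$ on $\mathbb N$ such that:*

(i) *$\mu_1(0)=0$ and $\mu_0(0)\ge1-15/\Delta$;*

(ii) *$\operatorname{orth}(\mu_0-\mu_1)\ge d$;*

(iii) *$\mathbf E_{t\sim\mu_b}\,e^{t/L}\le e^{24/L}$ for $b=0,1$.*

*Proof.* Let $A=\{0,1,\Delta\}\cup\{2\Delta i^2:i\in[d]\}$. For $t\in A$, let $\omega(t)$ be proportional to $\prod_{s\in A\setminus\{t\}}(t-s)^{-1}$, scaled so that $\omega(0)=1$. These are the weights of a divided difference, so $\omega$ annihilates all polynomials of degree at most $d+1$. Its signs alternate along $A$, so $\omega(1)<0$. We have
$$|\omega(\Delta)|=\frac1{\Delta-1}\prod_{i=1}^d\Big(1-\frac1{2i^2}\Big)^{-1}\le\frac{2}{\Delta}\Big(1-\frac{\pi^2}{12}\Big)^{-1}\le\frac{12}\Delta.$$
For $t=2\Delta i^2$,
$$|\omega(t)|=\frac{2\Delta}{(t-1)(t-\Delta)}\cdot\frac{d!\,d!}{(d-i)!\,(d+i)!}\le\frac{2}{\Delta i^4}\,e^{-i^2/(2d)}.$$
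The last step uses $t-1\ge t-\Delta\ge t/2$ and bounds the ratio of factorials by $(1-\frac{i}{2d})^i$.

The positive and negative parts of $\omega$ have equal mass, at least $1$. Normalize them to obtain $\mu_0$ and $\mu_1$, respectively. Then (ii) is immediate, and (i) follows from $\sum_{t\ge\Delta}|\omega(t)|\le15/\Delta$. For (iii), use $e^x-1\le xe^x$ together with $\mu_b(1)\le1$ and $\mu_b\le|\omega|$:
$$\mathbf E_{\mu_b}e^{t/L}-1\le\frac1L\Big(e^{1/8}+12e^{1/4}+\sum_{i\ge1}\frac4{i^2}\Big)\le\frac{24}L.\qquad∎$$

### 3.2. Block-composition

A general composition theorem for approximate degree was recently given by Pednekar and Podder [13]. The following elementary substitute is enough for us.

**Lemma 3.3.** *For all nonconstant Boolean functions $f\colon\{0,1\}^N\to\{0,1\}$ and $g$, and all $k\ge1$,*
$$\widetilde{\deg}(f\circ\mathrm{MAJ}_{2k+1}\circ g)=\Omega\big(N^{-2/k}\,\widetilde{\deg}(f)\,\widetilde{\deg}(g)\big).$$

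*Proof.* Put $\eta=\frac18(20N)^{-1/(k+1)}$ and $d=\deg_{1/2-\eta}(g)\ge1$. Write a dual witness for this degree as $(\mu_1-\mu_0)/2$, where $\mu_0,\mu_1$ are distributions. Then $\operatorname{orth}(\mu_0-\mu_1)\ge d$, and $g\ne b$ with probability less than $2\eta$ under $\mu_b$. Under $\mu_b^{\otimes(2k+1)}$, the majority is therefore wrong with probability at most $2^{2k+1}(2\eta)^{k+1}=1/(40N)$.

Let $P$ approximate the composition within $1/3$. The polynomial in Proposition 2.1 approximates $f$ within $\frac13+\frac1{40}<\frac25$. Hence $\deg P\ge d\deg_{2/5}(f)$, and (2.1) completes the proof. ∎

## 4. The approximate degree of programs

In this section, asymptotic notation may hide a dependence on the constant $k$.

### 4.1. Input compression

**Theorem 4.1.** *Fix $k\ge2$. Let $f$ be a nonconstant program of height $t$ and size $S$ with $N$ variables, where $N$ is sufficiently large. Then there is a program $f'$ of height $t+2\lceil\log_2k\rceil+2$ and size $S+O(N^2)$, with $O(N^{1+1/k})$ variables, such that*
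$$\widetilde{\deg}(f')=\Omega\Big(N^{-2/k}\sqrt{N\,\widetilde{\deg}(f)}\Big).$$

*Proof.* Abbreviate $q=\widetilde{\deg}(f)$, and set
$$R=kN,\qquad\theta=48R,\qquad\Delta=\lceil15(40N)^{1/k}\rceil,$$
$$d=\big\lceil N^{-2/k}\sqrt{N/q}\,\big\rceil,\qquad D=\big\lceil N^{-2/k}\sqrt{Nq}\,\big\rceil,\qquad L=4\Delta d.$$
Since $1\le q\le N$, we have $dD\le4N^{1-2/k}$. Thus $LD=O(N^{1-1/k})$, and for large $N$,
$$12LD\ln(2\theta)\le\theta. \tag{4.1}$$

**Step 1: The construction.** Call the $R$ pairs $(j,i)\in[N]\times[k]$ *cells*. Give each cell $c$ a distinct name $(c_1,\dots,c_k)\in[b]^k$, where $b=\lceil R^{1/k}\rceil$. The variables of $f'$ are $x_{s,r,a}$ for $s\in[\theta]$, $r\in[k]$, and $a\in[b]$. Define
$$C_c(x)=\bigvee_{s=1}^\theta\bigwedge_{r=1}^kx_{s,r,c_r},\qquad f'(x)=f\Big(\bigwedge_{i=1}^kC_{(1,i)}(x),\dots,\bigwedge_{i=1}^kC_{(N,i)}(x)\Big).$$
The bounds on the height, size, and number of variables follow from Section 2.3.

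Let $P$ approximate $f'$ within $1/3$. If $\deg P>D$, we are done, so assume $\deg P\le D$. Given $y_1,\dots,y_\theta\in\{0,e_1,\dots,e_R\}$, substitute
$$x_{s,r,a}=\sum_{c\,:\,c_r=a}y_{s,c}.$$
Then $C_c(x)=1$ if and only if some $y_s$ equals $e_c$.

For $v\in\mathbb N^R$, let $g(v)$ be the value of $f$ on the string whose $j$th bit indicates whether $v_{(j,1)},\dots,v_{(j,k)}$ are all positive. Fact 2.2 gives a polynomial $P^*$ with $\deg P^*\le\deg P$ and
$$|P^*(v)-g(v)|\le1/3\qquad\text{for }|v|\le\theta. \tag{4.2}$$

**Step 2: Key distributions.** Take $\mu_0,\mu_1$ from Lemma 3.2. For $z\in\{0,1\}^N$, let $\Lambda_z=\bigotimes_j\mu_{z_j}^{\otimes k}$. By Lemma 3.2(i),
$$\Pr_{v\sim\Lambda_z}[g(v)\ne f(z)]\le N(15/\Delta)^k\le1/40. \tag{4.3}$$
By Lemma 3.2(iii) and Markov's inequality,
$$\Pr_{v\sim\Lambda_z}[\,|v|\ge m\,]\le e^{(24R-m)/L}\le e^{-m/(2L)}\qquad\text{for }m\ge\theta. \tag{4.4}$$

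**Step 3: Transferring the mass.** Using Lemma 3.1, define
$$\tilde\Lambda_z=\Lambda_z-\sum_{|u|>\theta}\Lambda_z(u)\,\zeta_u.$$
Since $D\le\theta$, this function is supported on inputs of weight at most $\theta$. Moreover, $\operatorname{orth}(\Lambda_z-\tilde\Lambda_z)>D$.

By (4.1), we have $(2m)^D\le e^{m/(4L)}$ for all $m\ge\theta$, as well as $e^{-\theta/(4L)}\le(2\theta)^{-3}$ and $L\le\theta$. Combining these with (4.4),
$$\|\Lambda_z-\tilde\Lambda_z\|_1\le\sum_{m>\theta}2(2m)^De^{-m/(2L)}\le8Le^{-\theta/(4L)}\le\theta^{-2}\le\frac1{100}. \tag{4.5}$$

**Step 4: Finishing the proof.** Let $p(z)=\langle\Lambda_z,P^*\rangle$. By Proposition 2.1, $\deg p\le(\deg P)/d$. By Step 3, we have $p(z)-f(z)=\langle\tilde\Lambda_z,P^*-f(z)\rangle$. Now (4.2), (4.3), and (4.5) give
$$|p(z)-f(z)|\le\frac13+\frac1{40}+\frac43\cdot\frac1{100}<\frac25.$$
Therefore $\deg P\ge d\deg_{2/5}(f)=\Omega(dq)$, as required. ∎

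### 4.2. Hardness amplification

Call $\alpha$ *attainable* if, for some fixed height and every large $S$, there is a program of that height with size $O(S)$ and approximate degree $\Omega(S^\alpha)$. Compression squares the size of a program. As in [6], we recover this loss by composing with further hard programs.

**Theorem 4.2.** *If $\alpha\in[0,1]$ is attainable, then so is every $\beta<(1+3\alpha)/4$.*

*Proof.* Let $f$ have size $O(S)$ and approximate degree $\Omega(S^\alpha)$. After adding unused variables, we may assume that it has $\Theta(S)$ variables. Fix $k\ge2$. Theorem 4.1 gives a program $f'$ of size $O(S^2)$, with $N'=O(S^{1+1/k})$ variables and approximate degree $\Omega(S^{(1+\alpha)/2-2/k})$.

Consider $F=f'\circ\mathrm{MAJ}_{2k+1}\circ f$. Majority on $2k+1$ bits is a monotone DNF formula of constant size. Hence $F$ is a program of height independent of $S$, and its size is $O(S^2+N'S)=O(S^{2+1/k})$. By Lemma 3.3 and $N'=O(S^2)$,
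$$\widetilde{\deg}(F)=\Omega\big(S^{(1+3\alpha)/2-6/k}\big).$$
The ratio of this exponent to $2+1/k$ tends to $(1+3\alpha)/4$ as $k\to\infty$. ∎

**Corollary 4.3.** *Every $\alpha<1$ is attainable.*

*Proof.* The program $z_1\wedge z_1$ attains $0$. By Theorem 4.2, the supremum $\alpha^*\le 1$ of the attainable exponents obeys $\alpha^*\ge(1+3\alpha^*)/4$. Thus $\alpha^*=1$. ∎

## 5. Composition on sparse inputs

Call a matrix $y\in\{0,1\}^{N\times M}$ *sparse* if each row has at most one nonzero entry. For any $y$, let $z(y)\in\{0,1\}^N$ indicate the nonzero rows. We show that computing $f(z(y))$ multiplies the degree by $\sqrt M$, even if correctness is required only on sparse matrices. For quantum query complexity, a related composition theorem was proved by Brassard et al. [5].

### 5.1. Growth near the origin

The following estimate is a multivariate form of Bernstein's classical growth bound [4].

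**Lemma 5.1.** *Let $P$ be a multilinear polynomial of degree at most $D$ with $|P|\le1$ on $\{0,1\}^m$. If $y\in\mathbb C^m$ and $|y_j|\le\rho$ for all $j$, then $|P(y)|\le e^{2D\sqrt\rho}$.*

*Proof.* By multilinearity, $|P|\le1$ on $[0,1]^m$. Choose reals $a_j,b_j$ with $y_j=\sin^2(a_j+\mathrm ib_j)$. Then $|y_j|=\sin^2a_j+\sinh^2b_j\ge b_j^2$, so $|b_j|\le\sqrt\rho$. Define
$$h(\xi)=P\big(\sin^2(a_1+\xi b_1),\dots,\sin^2(a_m+\xi b_m)\big).$$
This is a finite linear combination of exponentials $e^{\mathrm i\lambda\xi}$ with real $|\lambda|\le2D\sqrt\rho$. Consequently, $e^{2\mathrm iD\sqrt\rho\,\xi}\,h(\xi)$ is bounded on the upper half-plane, and its modulus is at most $1$ on the real line. By the Phragmén–Lindelöf principle, its modulus is at most $1$ at $\xi=\mathrm i$. It remains to note that $h(\mathrm i)=P(y)$. ∎

### 5.2. The composition theorem

**Theorem 5.2.** *Let $f\colon\{0,1\}^N\to\{0,1\}$. Let $P$ be a polynomial of degree $D$ such that $|P|\le4/3$ on $\{0,1\}^{N\times M}$ and $|P(y)-f(z(y))|\le1/3$ for all sparse $y$. Then*
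$$\deg_{2/5}(f)\le\frac{6D}{\sqrt M}+6.$$

*Proof.* We may assume that $P$ is multilinear. Fix $z\in\{0,1\}^N$. Draw a sparse matrix $y$ by placing a single $1$ in each row $i$ with $z_i=1$, at independent uniformly random positions. Then $|\mathbf EP(y)-f(z)|\le1/3$. The product of $\ell$ distinct entries of row $i$ has expectation $1$ for $\ell=0$, expectation $z_i/M$ for $\ell=1$, and expectation $0$ for $\ell\ge2$.

Now let $\phi_1,\dots,\phi_N$ be independent copies of $2e^{\mathrm i\tau}$, where $\tau$ has density $(1+\cos\tau)/(2\pi)$ on $[0,2\pi]$. Then
$$\mathbf E\,\phi_i=1,\qquad\mathbf E\,\phi_i^\ell=0\quad(\ell\ge2).$$
Let $Y$ be the complex matrix in which every entry of row $i$ equals $z_i\phi_i/M$. Every multilinear monomial has the same expectation at $Y$ as at $y$, whence
$$\mathbf EP(y)=\mathbf EP(Y).$$

Write $P=\sum_jP_j$, with $P_j$ homogeneous of degree $j$. The entries of $Y$ have modulus at most $2/M$. Apply Cauchy's estimate to $\xi\mapsto P(\xi Y)$ on the circle $|\xi|=2$. By Lemma 5.1 with $\rho=4/M$,
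$$|P_j(Y)|\le\tfrac43\,2^{-j}e^{4D/\sqrt M}.$$
Take $J=\lceil6D/\sqrt M\rceil+5$. Since $e^4<2^6$, we obtain $\sum_{j>J}|P_j(Y)|\le1/24$.

Thus $\sum_{j\le J}\mathbf EP_j(Y)$ is within $\frac13+\frac1{24}<\frac25$ of $f(z)$. As a function of $z$, this sum is a real polynomial of degree at most $J$. ∎

## 6. The approximate degree of subgraph detection

### 6.1. Programs as partite graphs

Define rooted trees $B_t$ recursively. The tree $B_0$ is a single vertex. The root of $B_t$ has one child, whose left and right children are the roots of two copies of $B_{t-1}$.

With a program $F$ of height $t$, we associate a $B_t$-partite graph $G_F$. The root of each copy of $B_i$ receives, as its class, a private copy of the gates of level $i$. For $i\ge1$, its child receives a private copy of the terms of level $i$. Each term is joined to the gate it belongs to, to its first argument in the left class, and to its second argument in the right class. If $F$ has size $O(S)$, then $G_F$ has $O(S)$ vertices and edges.

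**Proposition 6.1.** *$F(z)=1$ if and only if $G_F$ has a transversal that selects, at every leaf of $B_t$, a variable $i$ with $z_i=1$.*

*Proof.* A gate is true if and only if one of its terms has two true arguments. The claim follows by induction on the level. ∎

### 6.2. Trees

*Proof of Theorem 1.1.* We may assume $\epsilon<1$. Corollary 4.3 gives a height $t$ and, for every large $S$, a program $F$ of that height with size $O(S)$ and $\widetilde{\deg}(F)=\Omega(S^{1-\epsilon})$. Let $N$ be its number of variables, and let $y\in\{0,1\}^{N\times S}$.

**Step 1: The pattern.** Obtain $B^+$ from $B_t$ by attaching a path $\beta,\beta',\beta''$ at each leaf $\beta$. Obtain $T_0$ by subdividing every edge of $B^+$ once. Call the root and the vertices $\beta''$ *terminals*.

To each terminal, attach two new neighbors. One is a leaf, and the other carries two leaves of its own. The resulting tree is $T$. It has maximum degree $3$ and depends only on $\epsilon$. Let $H$ be any graph having $T$ as a limb.

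**Step 2: The host.** Extend $G_F$ to a $B^+$-partite graph $G^+(y)$ as follows. The class of $\beta'$ is a copy of $[S]$. The class of $\beta''$ is a single vertex, adjacent to all of $U_{\beta'}$. A variable $i\in U_\beta$ is adjacent to $m\in U_{\beta'}$ if and only if $y_{i,m}=1$. By Proposition 6.1,
$$G^+(y)\text{ has a transversal}\iff F(z(y))=1. \tag{6.1}$$

Next, subdivide every edge of $G^+(y)$ that does not depend on $y$. Between $U_\beta$ and $U_{\beta'}$, replace the edges by one new vertex for each variable $i$. This vertex is adjacent to $i\in U_\beta$ and to those $m\in U_{\beta'}$ with $y_{i,m}=1$. The result is a $T_0$-partite graph, and (6.1) holds for it too. When $y$ is sparse, all the newly introduced vertices have degree at most $2$.

The classes of the terminals are singletons. We may therefore add one copy of each vertex of $H$ outside $T_0$ and each edge of $H$ outside $T_0$. This gives an $H$-partite graph $G(y)$ with $O(S)$ vertices. Choose $S=\Theta(n)$ so that there are at most $n$ vertices, and pad with isolated vertices. Every entry of the adjacency matrix of $G(y)$ is a constant or a variable $y_{i,m}$.

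**Step 3: Rigidity.** We claim that for sparse $y$,
$$H\subseteq G(y)\iff F(z(y))=1. \tag{6.2}$$
If $F(z(y))=1$, a transversal together with the added vertices is a copy of $H$.

For the converse, let $\varphi\colon H\to G(y)$ be an embedding. Let $\pi\colon G(y)\to H$ be the homomorphism that sends each vertex to the label of its class, defined arbitrarily on the padding.

Call an edge *thick* if both its endpoints have degree at least $3$. No edge of $T_0$ is thick in $H$, and no edge lying over $T_0$ is thick in $G(y)$, because each such edge has a subdivision vertex as an endpoint. The remaining edges are common to $H$ and $G(y)$. Their endpoints have the same degrees in both graphs, except for the terminals, which have degree at least $3$ in both. So $H$ and $G(y)$ have the same thick edges. Let $W$ be the set of their endpoints, and note that $W$ contains every terminal.

An embedding maps thick edges injectively to thick edges. Hence $\varphi$ permutes $W$, and so does the endomorphism $\psi=\pi\varphi$ of $H$. Choose $j\ge1$ such that $\psi^j$ fixes $W$ pointwise.

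Consider the path in $T_0$ from the root to another terminal. Since $T$ is a limb, each edge of this path separates its two ends in $H$. The path is therefore the only walk of its length between them, and $\psi^j$ must fix it pointwise. These paths cover $T_0$, so $\psi^j$ is the identity on $T_0$.

It follows that the homomorphism $\varphi\psi^{j-1}\colon H\to G(y)$ sends each $v\in V(T_0)$ into $U_v$. This is a transversal of the $T_0$-partite graph, and $F(z(y))=1$ by (6.1). We have proved (6.2).

**Step 4: Finishing the proof.** Restrict an approximant for $\mathrm{SUB}_{H,n}$ to the graphs $G(y)$. The resulting polynomial in $y$ is bounded by $4/3$ for all $y$. By (6.2), it approximates $F(z(y))$ for sparse $y$. Theorem 5.2 gives
$$\widetilde{\deg}(\mathrm{SUB}_{H,n})\ge\frac{\sqrt S}{6}\big(\deg_{2/5}(F)-6\big)=\Omega(n^{3/2-\epsilon}).\qquad∎$$

### 6.3. Treewidth two

*Proof of Theorem 1.3.* We may assume $\epsilon<1$. Take a program $F$ of constant height $t$ and size $O(S)$, with $N=O(S)$ variables and $\widetilde{\deg}(F)=\Omega(S^{1-\epsilon/4})$. Let $k=\lceil4/\epsilon\rceil$. Then $F_1=F\circ\mathrm{MAJ}_{2k+1}$ is a program of constant height $t_1$ and size $O(S)$, with $N_1=(2k+1)N$ variables. By Lemma 3.3,
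$$\widetilde{\deg}(F_1\circ F)=\Omega(S^{2-\epsilon}). \tag{6.3}$$
We view the input to $F_1\circ F$ as a matrix $X\in\{0,1\}^{N_1\times N}$, with $F$ applied to each row.

Form a graph $K$ from $B_{t_1}$ as follows. For each leaf $\beta$, add a disjoint copy of $B_t$ and join $\beta$ to all leaves of that copy. A tree with one additional vertex has treewidth at most $2$, and gluing at cut vertices preserves this bound. Moreover, $K$ is bipartite because all leaves of $B_t$ have the same depth.

Define a $K$-partite graph $G(X)$ by placing $G_{F_1}$ over $B_{t_1}$ and a copy of $G_F$ over each copy of $B_t$. For each leaf $\beta$ of $B_{t_1}$ and each leaf $\lambda$ of its copy of $B_t$, join $j\in U_\beta$ to $i\in U_\lambda$ if and only if $X_{j,i}=1$.

By Proposition 6.1, a choice of $j\in U_\beta$ extends over the attached copy of $B_t$ if and only if $F$ accepts row $j$. A second application of the proposition shows that
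$$G(X)\text{ has a transversal}\iff(F_1\circ F)(X)=1. \tag{6.4}$$

Assign distinct odd integers $\ell_v\ge3$ to the vertices $v$ of $K$. Obtain $H$ by attaching to each $v$ a cycle of length $\ell_v$ whose other vertices are new. Then $H$ has treewidth $2$. Likewise, obtain $G'(X)$ by attaching a private cycle of length $\ell_v$ to every vertex of $U_v$. A transversal of $G(X)$ clearly gives a copy of $H$ in $G'(X)$.

Conversely, $G(X)$ is bipartite, so the attached cycles are the only odd cycles of $G'(X)$. An embedding of $H$ must therefore send the cycle at $v$ to a cycle attached at some $u\in U_v$. The vertex $v$ has degree at least $3$, and every vertex of the image cycle other than $u$ has degree $2$. Hence $v$ maps to $u$, and the embedding yields a transversal.

The graph $G'(X)$ has $O(S)$ vertices, and its adjacency entries are constants or entries of $X$. Taking $S=\Theta(n)$, the theorem follows from (6.3) and (6.4). ∎

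### 6.4. Patterns with wide cores

The passage through minors and cores is standard; see Li, Razborov, and Rossman [12]. We include it for completeness.

*Proof of Theorem 1.4.* We have two families of partite graphs with $O(S)$ vertices, whose adjacency entries are constants or variables.

- For the $B^+$-partite graphs $G^+(y)$, the existence of a transversal has approximate degree $\Omega(S^{3/2-\epsilon})$, by (6.1) and Theorem 5.2.
- For the $K$-partite graphs $G(X)$, it has approximate degree $\Omega(S^{2-\epsilon})$, by (6.3) and (6.4).

The graph $B^+$ is a tree, and $K$ is planar because it has treewidth at most $2$. By the theorems of Robertson and Seymour, every graph of sufficiently large pathwidth contains a given tree as a minor [15], and every graph of sufficiently large treewidth contains a given planar graph as a minor [16].

Let $C$ be the core of $H$, and let $J$ be a minor of $C$. It suffices to reduce the transversal problem for a $J$-partite graph $G$ to detecting $H$, with a constant-factor increase in the number of vertices.

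Fix connected branch sets in $C$ for the vertices of $J$, and one connecting edge of $C$ for each edge of $J$. Define a $C$-partite graph $G_C$ as follows. Each vertex in the branch set of $v$ receives a copy of $U_v$, and every other vertex receives a singleton. Place identity matchings over the edges inside branch sets, the corresponding edges of $G$ over the connecting edges, and complete bipartite graphs over all remaining edges. Then $G_C$ has a transversal if and only if $G$ does.

Fix a homomorphism $r\colon H\to C$. Let $G_H$ have as vertices the pairs $(v,u)$, where $v\in V(H)$ and $u$ lies in the class of $r(v)$. Join $(v,u)$ and $(v',u')$ whenever $vv'\in E(H)$ and $uu'\in E(G_C)$. A transversal of $G_C$ gives a copy of $H$ in $G_H$.

Conversely, a copy of $H$ in $G_H$ gives a homomorphism $\chi\colon C\to G_C$, by restricting to $C$ and projecting onto the second coordinate. Following $\chi$ by the class map gives an endomorphism $\sigma$ of $C$. Since $C$ is a core, $\sigma$ is an automorphism. Thus $\chi\sigma^{-1}$ is a transversal of $G_C$. ∎

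## References

[1] A. Ambainis. Polynomial degree and lower bounds in quantum complexity: Collision and element distinctness with small range. *Theory of Computing*, 2005.

[2] R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf. Quantum lower bounds by polynomials. *J. ACM*, 2001.

[3] A. Belovs and B. Reichardt. Span programs and quantum algorithms for st-connectivity and claw detection. *ESA*, 2012.

[4] R. P. Boas. *Entire Functions*. Academic Press, 1954.

[5] G. Brassard, P. Høyer, K. Kalach, M. Kaplan, S. Laplante, and L. Salvail. Merkle puzzles in a quantum world. *CRYPTO*, 2011.

[6] M. Bun, R. Kothari, and J. Thaler. Quantum algorithms and approximating polynomials for composed functions with shared inputs. *SODA*, 2019.

[7] M. Bun and J. Thaler. A nearly optimal lower bound on the approximate degree of AC⁰. *FOCS*, 2017.

[8] A. Childs and R. Kothari. Quantum query complexity of minor-closed graph properties. *SIAM J. Comput.*, 2012.

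[9] A. Cornelissen, A. S. Gilani, and X. Zhou. A quantum lower bound for triangle finding. arXiv:2611.06751, 2026.

[10] A. S. Gilani and X. Zhou. Superlinear quantum query lower bounds for subgraph detection. arXiv:2609.40263, 2026.

[11] T. Lee. A superlinear quantum query lower bound for four-cycle detection. arXiv:2612.16258, 2026.

[12] Y. Li, A. Razborov, and B. Rossman. On the AC⁰ complexity of subgraph isomorphism. *SIAM J. Comput.*, 2017.

[13] S. Pednekar and S. Podder. A general composition theorem for approximate degree. arXiv:2609.30139, 2026.

[14] A. Razborov and A. Sherstov. The sign-rank of AC⁰. *SIAM J. Comput.*, 2010.

[15] N. Robertson and P. Seymour. Graph minors. I. Excluding a forest. *J. Combin. Theory Ser. B*, 1983.

[16] N. Robertson and P. Seymour. Graph minors. V. Excluding a planar graph. *J. Combin. Theory Ser. B*, 1986.

[17] A. Schwenk. Almost all trees are cospectral. In *New Directions in the Theory of Graphs*, 1973.

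[18] S. Senge. LAIF: Autoresearch for the rest of us. arXiv:2612.01141, Section 10.33.14, 2026.

[19] A. Sherstov. The approximate degree of DNF and CNF formulas. *STOC*, 2022.

[20] A. Sherstov and P. Wu. Near-optimal lower bounds on the threshold degree and sign-rank of AC⁰. arXiv:1901.00988, 2019.

[21] R. Špalek. A dual polynomial for OR. arXiv:0803.4516, 2008.
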